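\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title{Families of curves of slope less than five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a relatively minimal fibration of genus $g$ has slope at least $5(g-1)/(g+2)$ unless all its smooth fibers are double or triple covers. For $g\geq 24$ we show that such covers are the only smooth curves in the stable base locus of $(7+30/g)\lambda-\delta$ on $\Mb_g$. We also lower the constant in Szpiro's inequality for arbitrary semistable families from $4g+2$ to $3g+O(\log g)$.
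\end{abstract}

\maketitle

\section{Introduction}

Let $f\colon X\to B$ be a relatively minimal fibration of genus $g\geq2$ from a smooth complex projective surface to a smooth curve. Its basic invariants are $K_f^2=\omega_f^2$ and $\chi_f=\deg f_*\omega_f$, and their ratio is called the slope of $f$. Xiao \cite{Xi} and Cornalba and Harris \cite{CH} proved that the slope is at least $4-4/g$, a value attained by hyperelliptic families. A semistable family has slope less than $12-s$ exactly when it meets the class $s\lambda-\delta$ on $\Mb_g$ negatively, and it then lies in the stable base locus of that class.

Since the work of Harris and Morrison \cite{HM}, one has expected small slope to force the fibers to be covers of small degree (see also \cite{Ko} and \cite{St}). In large genus, double covers give slopes near $4$ (\cite{BZ}, \cite{CS}) and trigonal curves give slopes near $24/5$ \cite{St}. Fedorchuk and Jensen proved the lower bound $5-6/g$ for families through a general curve, by showing that its second Hilbert point is semistable \cite{FJ}. Much stronger bounds are now known for a general curve of large genus \cite{BG}, but these results do not identify the exceptional curves. In that direction, Lu and Zuo combined Xiao's method with the multiplication map $\Sym^2f_*\omega_f\to f_*\omega_f^{2}$ \cite{LZ}. Their bound has leading constant $9/2$ when double covers are excluded. It improves as covers of higher degree are excluded, but the constant remains below $5$. In this paper we show that, asymptotically, only the degrees two and three occur below slope $5$.

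We call a smooth curve a \emph{double} or \emph{triple cover} if it has a morphism of degree two or three onto a smooth curve of any genus.

\begin{theorem}\label{thm:slope}
If some smooth fiber of $f$ is neither a double nor a triple cover, then
\[ K_f^2\geq\frac{5(g-1)}{g+2}\,\chi_f. \]
\end{theorem}

As in \cite{LZ}, we multiply the pieces of the Harder--Narasimhan filtration of $f_*\omega_f$, and we use Castelnuovo's estimate for the pieces that map the fiber birationally. The loss in earlier arguments comes from the other pieces. We cut the filtration at the point where the image of the fiber first leaves a certain ruled surface. Above that point the products fall into four independent families, and the Brunn--Minkowski inequality shows that these recover the whole loss. This step is modeled on sumset estimates for sets lying on a few parallel lines; see \cite{BCZ} for the analogy between sumsets and products of linear series.

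Our estimate holds for every filtration of the canonical series, so it also produces effective divisors.

\begin{theorem}\label{thm:base}
Let $g\geq24$ and let $s\geq7+30/g$ be rational. Every smooth curve in the stable base locus of $s\lambda-\delta$ on $\Mb_g$ is a double or triple cover.
\end{theorem}

In the last part of the paper we give an application with no hypothesis on the fibers. Suppose that $f$ is semistable and not isotrivial. Let $b$ be the genus of $B$, let $S\subset B$ be the set of critical values, and let $\delta_f$ be the number of nodes in the fibers. Szpiro's inequality in genus $g$ states that $\delta_f\leq(4g+2)(2b-2+|S|)$ (see \cite{Sz} for genus one and \cite{SX} for the later history). We improve the leading coefficient.

\begin{theorem}\label{thm:szpiro}
For every non-isotrivial semistable fibration of genus $g\geq2$,
\[ \delta_f\leq\big(3g+4\log_2(2g-2)\big)\,(2b-2+|S|). \]
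\end{theorem}

Neither of the two exceptions in Theorem \ref{thm:slope} can be removed (Example \ref{ex:cyclic}). On the other hand, we do not reach the exact bound $5-6/g$ of \cite{FJ}, and we do not claim that the leading constants $5$, $7$ and $3$ in the three theorems are optimal.

\section{Preliminaries}

We work over $\C$. On $\Mb_g$ we write $\lambda$ for the Hodge class, $\delta$ for the total boundary, and $\kappa=12\lambda-\delta$.

Let $C$ be a smooth non-hyperelliptic curve of genus $g\geq4$. A curve of genus at least two which is neither a double nor a triple cover is of this kind. A \emph{weighted basis} is a basis $x_1,\dots,x_g$ of $V=H^0(\omega_C)$ together with real numbers $w_1\geq\dots\geq w_g$. We put
\[ |w|=\sum_i w_i,\qquad V_i=\langle x_1,\dots,x_i\rangle,\qquad i(t)=\#\{i \mid w_i\geq t\}, \]
and we let $d_i$ be the degree of the moving part of $V_i$.

The monomial $x_ix_j$ has weight $w_i+w_j$. By Noether's theorem these monomials span $H^0(\omega_C^2)$. Let $H$ be the largest total weight of a basis of $H^0(\omega_C^2)$ consisting of monomials. Adding a constant $c$ to all $w_i$ adds $(6g-6)c$ to $H$. Let $W_u$ be the span of the monomials of weight at least $u$. When $w_g\geq0$, choosing monomials in order of decreasing weight gives
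\begin{equation}\label{eq:H}
H=\int_0^\infty\dim W_u\,du .
\end{equation}
In particular $H$ depends only on the flag $V_\bullet$ and the weights. When $w_g\geq 0$ we also put
\[ I=2\int_0^{w_1}d_{i(t)}\,dt. \]

The following estimates are classical \cite[Chapter III]{ACGH}.

\begin{lemma}\label{lem:cast}
We have $d_i\geq2i-2$. If $V_i$ maps $C$ birationally onto its image, then the space $V_i^2\subset H^0(\omega_C^2)$ spanned by products has dimension at least $3i-3$.
\end{lemma}

\begin{proof}
The first statement is Clifford's theorem. For the second, a general $x\in V_i$ cuts the image of $C$ in $d_i$ points of $\PP^{i-2}$ in linear general position. They impose at least $\min(d_i,2i-3)=2i-3$ conditions on quadrics, and the $i$-dimensional space $xV_i$ vanishes on them.
\end{proof}

Now let $C$ be a smooth fiber of $f$. Restrict the Harder--Narasimhan filtration of $E=f_*\omega_f$ to $C$, choose a basis adapted to it, and take the slopes as weights. Then $|w|=\chi_f$, and $w_g\geq0$ because $E$ is nef. We always use such a weighted basis on a fiber. The first inequality below is the multiplication argument used in \cite{LZ}, and the other two are Xiao's.

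\begin{lemma}\label{lem:HN}
We have $K_f^2\geq H-|w|$ and $K_f^2\geq(2g-2)w_1$. If $C$ is a general fiber, then also $K_f^2\geq I$.
\end{lemma}

\begin{proof}
For a vector bundle $G$ on $B$, let $G^{\geq t}$ be the piece of its Harder--Narasimhan filtration with slopes at least $t$. Let $E_2=f_*\omega_f^2$. A tensor product of semistable bundles is semistable, so multiplication sends $E^{\geq t}\otimes E^{\geq t'}$ into $E_2^{\geq t+t'}$. Restricting to $C$ shows that $E_2^{\geq u}$ has rank at least $\dim W_u$. In particular all slopes of $E_2$ are nonnegative, and $\deg E_2\geq H$ by \eqref{eq:H}. Since $R^1f_*\omega_f^2=0$, Riemann--Roch gives $\deg E_2=K_f^2+\chi_f$. This is the first inequality.

Let $\mu_1>\dots>\mu_n$ be the distinct slopes of $E$, and let $e_j$ be the degree of the moving part of $E^{\geq\mu_j}$ on a general fiber. Put $\mu_{n+1}=0$ and $e_{n+1}=2g-2$. Xiao's inequalities \cite{Xi} are
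\[ K_f^2\geq(2g-2)(\mu_1+\mu_n)\qquad\text{and}\qquad K_f^2\geq\sum_{j=1}^n(e_j+e_{j+1})(\mu_j-\mu_{j+1}). \]
As $e_{j+1}\geq e_j$, they imply the remaining statements.
\end{proof}

\section{The slope inequality}\label{sec:slope}

This section contains the proof of Theorem \ref{thm:slope}. We start with a lemma on products in a function field. For sequences $\alpha_1\geq\dots\geq\alpha_r\geq0$ and $\beta_1\geq\dots\geq\beta_{r'}\geq0$, set
\[ \gamma_n=\max_{i+j-1=n}(\alpha_i+\beta_j),\qquad P(\alpha,\beta)=\sum_{n=1}^{r+r'-1}\gamma_n,\qquad \alpha'=|\alpha|-\alpha_1,\qquad \beta'=|\beta|-\beta_1 . \]
The sequence $\gamma_n$ is nonincreasing.

\begin{lemma}\label{lem:prod}
Let $K$ be the function field of a curve. Let $a_1,\dots,a_r$ and $b_1,\dots,b_{r'}$ be two sequences in $K$, each linearly independent over $\C$, with weights $\alpha$ and $\beta$. Then some linearly independent set of products $a_ib_j$ has total weight at least $P(\alpha,\beta)$. Moreover:
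\begin{enumerate}
\item[(a)] $P(\alpha,\alpha)\geq4|\alpha|-2\alpha_1$;
\item[(b)] $P(\alpha,\beta)\geq|\alpha|+|\beta|+\beta'$ if $\alpha_1\geq\beta_1$;
\item[(c)] $P(\alpha,\beta)\geq|\alpha|+|\beta|+2\sqrt{\alpha'\beta'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The nonzero elements of an $i$-dimensional subspace of $K$ have exactly $i$ different orders at a given point of the curve. Adding orders, we see that $\langle a_1,\dots,a_i\rangle\cdot\langle b_1,\dots,b_j\rangle$ has dimension at least $i+j-1$. Hence the products of weight at least $\gamma_n$ span a space of dimension at least $n$. We can therefore choose independent products one at a time so that the $n$th has weight at least $\gamma_n$.

For (a), use the pairs $(1,1),(1,2),(2,2),(2,3),\dots,(r,r)$, whose weights add up to $4|\alpha|-\alpha_1-\alpha_r$. For (b), use $(1,1),\dots,(1,r'),(2,r'),\dots,(r,r')$, whose weights add up to at least $|\alpha|+|\beta|+(r'-1)\alpha_1$.

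For (c), consider the compact plane set
\[ \Sigma_\alpha=\bigcup_{i=1}^r\,[0,i-1]\times[0,\alpha_i], \]
which has area $\alpha'$. The Minkowski sum $\Sigma_\alpha+\Sigma_\beta$ is $\Sigma_\gamma$, which has area $P(\alpha,\beta)-\alpha_1-\beta_1$. By the Brunn--Minkowski inequality this area is at least $(\sqrt{\alpha'}+\sqrt{\beta'})^2$.
\end{proof}

We next set up notation that will be used again in Section \ref{sec:nodes}. Fix a weighted basis on $C$ with $w_g\geq0$, and put $w_{g+1}=0$. Let $p$ be the largest index for which the field
\[ K=\C(x_2/x_1,\dots,x_p/x_1) \]
is not all of $\C(C)$. Since $C$ is neither rational nor hyperelliptic, $2\leq p<g$. Thus $K$ is the function field of a curve $Y$. We call the degree $k\geq2$ of $C\to Y$ the \emph{index} of the basis. The function $y=x_{p+1}/x_1$ generates $\C(C)$ over $K$, so $1,y,\dots,y^{k-1}$ are independent over $K$.

Let $p\leq q\leq g$ and $\tau=w_{q+1}$. For $i\leq\min(q+1,g)$ we call $w_i-\tau\geq0$ the \emph{reduced weight} of $x_i$. Suppose that some linearly independent set of quadratic monomials in these $x_i$ has total reduced weight $N$. Then
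\begin{equation}\label{eq:cut}
H\geq6\sum_{i=1}^g\min(w_i,\tau)-6\tau+N.
\end{equation}
Indeed, the range $u\geq2\tau$ contributes at least $N$ to \eqref{eq:H}. For $0<t\leq\tau$ we have $i(t)>p$, so $\dim W_{2t}\geq3i(t)-3$ by Lemma \ref{lem:cast}. Integrating gives the other two terms.

Unless we say otherwise, $q$ will be the largest index such that
\[ V_q\subset(K+Ky)\,x_1 . \]
For $i\leq q$ write $x_i/x_1=u_i+v_iy$ with $u_i,v_i\in K$. By subtracting from each $x_i$ a linear combination of the preceding ones, we may assume that the nonzero $v_i$ are linearly independent over $\C$. This does not change the flag. The functions $x_i/x_1$ with $i\leq q$ now form two nonempty sequences
\[ a_1,\dots,a_r\qquad\text{and}\qquad b_1y+c_1,\dots,b_{r'}y+c_{r'}, \]
where $a_i,b_j,c_j\in K$, and where both the $a_i$ and the $b_j$ are linearly independent over $\C$. Let $\alpha$ and $\beta$ be their reduced weights. Then
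\begin{equation}\label{eq:sum}
\beta_1\leq\alpha_1=w_1-\tau,\qquad |w|=\sum_{i=1}^g\min(w_i,\tau)+|\alpha|+|\beta|.
\end{equation}
If $q<g$, the function $z=x_{q+1}/x_1$ lies outside $K+Ky$ and has reduced weight zero.

We identify a quadratic monomial with its quotient by $x_1^2$. When $k\geq3$, Lemma \ref{lem:prod} provides the first three of the following families, and the fourth is available if $q<g$.
\begin{enumerate}
\item[(I)] Products $a_ia_j$, which are independent elements of $K$, of total reduced weight at least $P(\alpha,\alpha)$.
\item[(II)] Products $a_i(b_jy+c_j)$, which lie in $K+Ky$ and are independent modulo $K$, of total reduced weight at least $P(\alpha,\beta)$.
\item[(III)] Products $(b_iy+c_i)(b_jy+c_j)$, which lie in $K+Ky+Ky^2$ and are independent modulo $K+Ky$, of total reduced weight at least $P(\beta,\beta)$.
\item[(IV)] The products $a_iz$, which are independent modulo any $K$-subspace not containing $z$, of total reduced weight $|\alpha|$.
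\end{enumerate}

\begin{prop}\label{prop:main}
If a weighted basis has index $k\geq4$, then $H\geq6|w|-6w_1$.
\end{prop}

\begin{proof}
Both sides change by the same amount when a constant is added to the weights, so we may assume $w_g\geq0$.

First we check that $q<g$. Otherwise every $x_i/x_1$ restricts to a linear combination of $1$ and $y$ on a general fiber of $C\to Y$. Four points of that fiber then impose at most two conditions on $V$, and so they move in a $g^2_4$. This contradicts Clifford's theorem, since $C$ is non-hyperelliptic of genus at least four.

By \eqref{eq:cut} and \eqref{eq:sum}, it suffices to find independent monomials with $N\geq6|\alpha|+6|\beta|-6\alpha_1$.

\medskip
\noindent\textit{Case 1: $z\notin K+Ky+Ky^2$.} The union of (I), (II), (III) and (IV) is independent. Parts (a) and (b) of Lemma \ref{lem:prod} give
\begin{align*}
N&\geq(4|\alpha|-2\alpha_1)+(|\alpha|+2|\beta|-\beta_1)+(4|\beta|-2\beta_1)+|\alpha|\\
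&=6|\alpha|+6|\beta|-2\alpha_1-3\beta_1 .
\end{align*}

\medskip
\noindent\textit{Case 2: $z\in K+Ky+Ky^2$.} The coefficient $v\in K$ of $y^2$ in $z$ is nonzero. Modulo $K+Ky+Ky^2$, the product $(b_jy+c_j)z$ is equal to $b_jvy^3$. Because $k\geq4$, these $r'$ products are independent modulo $K+Ky+Ky^2$. They form a fifth family (V), of total reduced weight $|\beta|$. We may take (I), (II) and (V) together with either (III) or (IV).

If $\alpha'\leq4\beta'$, then $2\sqrt{\alpha'\beta'}\geq\alpha'$. Taking (III) and using (a) and (c), we get
\begin{align*}
N&\geq(4|\alpha|-2\alpha_1)+(|\alpha|+|\beta|+\alpha')+(4|\beta|-2\beta_1)+|\beta|\\
&=6|\alpha|+6|\beta|-3\alpha_1-2\beta_1 .
\end{align*}
If $\alpha'\geq4\beta'$, then $2\sqrt{\alpha'\beta'}\geq4\beta'$. Taking (IV), we get
\begin{align*}
N&\geq(4|\alpha|-2\alpha_1)+(|\alpha|+|\beta|+4\beta')+|\alpha|+|\beta|\\
&=6|\alpha|+6|\beta|-2\alpha_1-4\beta_1 .
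\end{align*}
Since $\beta_1\leq\alpha_1$, each of the three estimates is sufficient.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slope}]
Let $C$ be a smooth fiber which is neither a double nor a triple cover. Every weighted basis on $C$ has index at least four. Proposition \ref{prop:main} and Lemma \ref{lem:HN} give
\begin{equation}\label{eq:refined}
K_f^2\geq5\chi_f-6w_1,
\end{equation}
where $w_1$ is the largest slope of $f_*\omega_f$. The same lemma gives $6w_1\leq3K_f^2/(g-1)$. Therefore $\frac{g+2}{g-1}K_f^2\geq5\chi_f$.
\end{proof}

The first of the next two examples shows that the hypothesis is needed, and the second is a consequence for flat surfaces.

\begin{example}\label{ex:cyclic}
Let $Y$ be a curve of genus $h$, and let $L=M\boxtimes\mathcal O(1)$ on $Y\times\PP^1$, where $M$ has large degree $m$. Let $X$ be the cyclic cover of degree $k$ branched along a general member of $|kL|$, with its projection $f$ to $\PP^1$. Then $\omega_f$ is the pullback of the nef class $K_Y+(k-1)L$, and
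\[ 2g-2=k\big(2h-2+(k-1)m\big),\qquad K_f^2=4(k-1)(g-1),\qquad \chi_f=\sum_{j=1}^{k-1}j(h-1+jm). \]
For $k=2$ and $k=3$ the slopes are
\[ \frac{4(g-1)}{g-h}\qquad\text{and}\qquad\frac{24(g-1)}{5g+1-6h}. \]
For each fixed $h$, both violate the bound of Theorem \ref{thm:slope} once $g$ is large.
\end{example}

\begin{example}
Consider a Teichm\"uller curve generated by an abelian differential with zeros of orders $m_1,\dots,m_n$, and let $L$ be the sum of its nonnegative Lyapunov exponents. After a finite cover it carries a semistable family. Put $\rho=2b-2+|S|$. By \cite[Section 4]{CM},
\[ \chi_f=\frac{\rho}{2}\,L,\qquad K_f^2=\frac{\rho}{2}\sum_j\frac{m_j(m_j+2)}{m_j+1}, \]
and $w_1=\rho/2$ \cite{YZ}. If one curve in the family is neither a double nor a triple cover, then \eqref{eq:refined} gives
\[ 5L\leq6+\sum_j\frac{m_j(m_j+2)}{m_j+1}<2g+n+4 . \]
For strata with few zeros this improves the general bound $L\leq(g+1)/2$ of Yu and Zuo \cite{YZ}.
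\end{example}

\section{The base locus of \texorpdfstring{$s\lambda-\delta$}{s lambda - delta}}

Here we prove Theorem \ref{thm:base}. Following Cornalba and Harris \cite{CH}, we obtain effective divisors from invariant polynomials. The term $6w_1$ in Proposition \ref{prop:main} prevents us from using the second Hilbert point alone, so we combine it with the Chow point.

Let $C$ be neither a double nor a triple cover. Its Chow form $R_C$ is the resultant of two sections $\sum u_ix_i$ and $\sum v_ix_i$ of $\omega_C$. It has bidegree $(2g-2,2g-2)$ in $(u,v)$. Give $u_i$ and $v_i$ the weight $w_i$, and let $e$ be the largest weight of a monomial occurring in $R_C$. Adding $c$ to all weights adds $(4g-4)c$ to $e$. We use Mumford's estimate \cite[Sections 2 and 4]{Mu}, stated there for the weights $w_1-w_i$. It says that if $w_g=0$, then for every sequence $1=i_1<\dots<i_n=g$,
\begin{equation}\label{eq:mumford}
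e\geq\sum_{l=1}^{n-1}(d_{i_l}+d_{i_{l+1}})(w_{i_l}-w_{i_{l+1}}).
\end{equation}

\begin{lemma}\label{lem:chow}
If $g\geq24$, then every weighted basis on $C$ satisfies
\[ e\geq\frac{4(g-1)}{g}|w|+\frac14\big(gw_1-|w|\big). \]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:degree}
d_i\geq\min\Big(3i-4,\ \frac{3i+g-4}{2}\Big).
\end{equation}
If $V_i$ is not birational, then $d_i\geq4(i-1)$. If it is birational with moving part $M$, then $h^0(2M)\geq3i-3$ by Lemma \ref{lem:cast}. Clifford's theorem gives the first bound in \eqref{eq:degree} when $2M$ is special, and Riemann--Roch gives the second when it is not.

The inequality of the lemma is unchanged by adding a constant to the weights, so assume $w_g=0$. Put $\epsilon_i=w_i-w_{i+1}\geq0$. The right side is $\sum_{i<g}N_i\epsilon_i$, where
\[ N_i=4i-\frac{4i}{g}+\frac{g-i}{4}. \]
Let $j=\lceil(g+4)/3\rceil$, so that $d_j\geq g$. Apply \eqref{eq:mumford} to the sequences $1,2,\dots,g$ and $1,j,j+1,\dots,g$, and average the results with coefficients $3/5$ and $2/5$. This gives $e\geq\sum_{i<g}N_i'\epsilon_i$, where by \eqref{eq:degree}
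\[ N_i'\geq\tfrac35(6i-6)+\tfrac25g\quad\text{for } i<j,\qquad N_i'\geq3i+g-\tfrac52\quad\text{for } i\geq j. \]
In the two ranges, $N_i'-N_i$ is at least
\[ \frac{3(g-i)}{20}-\frac{18}{5}+\frac{4i}{g}\qquad\text{and}\qquad\frac{3(g-i)}{4}-\frac52+\frac{4i}{g} \]
respectively. Both expressions are affine in $i$, and for $g\geq24$ both are nonnegative at $i=0$ and at $i=g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:base}]
Let $h_C\in(\bigwedge^{3g-3}\Sym^2V)^*$ represent the second Hilbert point of $C$. Its nonzero coordinates correspond to the monomial bases of $H^0(\omega_C^2)$. For a weighted basis with $|w|=0$, Proposition \ref{prop:main} and Lemma \ref{lem:chow} give $H\geq-6w_1$ and $e\geq gw_1/4$. Hence
\[ gH+24e\geq0 . \]
By the Hilbert--Mumford criterion, $h_C^{\otimes g}\otimes R_C^{\otimes24}$ is semistable for $\mathrm{SL}(V)$. So for some $N>0$ there is an invariant polynomial $\Phi$ of bidegree $(gN,24N)$ with $\Phi(h_C,R_C)\neq0$.

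Let $\pi$ be the universal curve over the stack $\Mb_g$ and let $E=\pi_*\omega_\pi$. Multiplication gives a map
\[ \textstyle\bigwedge^{3g-3}\Sym^2E\to\det\pi_*\omega_\pi^2, \]
whose target has class $\kappa+\lambda$. The resultant takes values in the Deligne pairing $\langle\omega_\pi,\omega_\pi\rangle$, which has class $\kappa$ \cite[Chapter XIII]{ACG}. Explicitly, on the total space of $E\oplus E$ it is the norm of the second section along the divisor of the first. This is regular wherever the first section vanishes on no component of the curve. The complement of that locus has codimension at least two, so the resultant is regular everywhere.

Substituting these two tensors into $\Phi$ gives a section that does not vanish at $[C]$. Since $\Phi$ transforms under $\mathrm{GL}(V)$ by a power of the determinant, the class of its line bundle is $N$ times
\[ g(\kappa+\lambda)+24\kappa-\frac{g(6g-6)+24(4g-4)}{g}\,\lambda=(g+24)(s_0\lambda-\delta), \]
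where
\[ s_0=7+\frac{30+96/g}{g+24}<7+\frac{30}{g}. \]
As $\lambda$ is semiample, $[C]$ lies outside the stable base locus of $s\lambda-\delta$ for all rational $s\geq s_0$.
\end{proof}

\section{The number of nodes}\label{sec:nodes}

We finish with the proof of Theorem \ref{thm:szpiro}. Let $f$ be semistable and not isotrivial. We allow $S$ to be any finite set containing the critical values, and put $\rho=2b-2+|S|>0$. We have $\delta_f=12\chi_f-K_f^2$. We will use the inequalities
\begin{equation}\label{eq:upper}
K_f^2\leq(2g-2)\rho\qquad\text{and}\qquad w_1\leq\rho/2 .
\end{equation}
The first is Vojta's \cite{Vo}. The second is the bound of Viehweg and Zuo for the slope of any subsheaf of $f_*\omega_f$ \cite{VZ}.

Let $\sigma(g)$ be the least constant such that $\delta_f\leq\sigma(g)\rho$ for all such families of genus $g$. In genus one we require a section, and $\sigma(1)\leq6$ \cite{Sz}. For $g\geq2$, Vojta's inequality and the slope bound $4-4/g$ give $\sigma(g)\leq4g+2$.

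We need two lemmas. The first treats the indices left out of Proposition \ref{prop:main}.

\begin{lemma}\label{lem:small}
Suppose that a general fiber $C$ is non-hyperelliptic of genus $g\geq4$, and let $k$ be the index of its weighted basis.
\begin{enumerate}
\item[(a)] If $k\geq3$, then $\delta_f\leq(3g+12)\rho$.
\item[(b)] If $k=2$ and $C\to Y$ has $n$ branch points, then $\delta_f\leq(3g+5+n/2)\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:upper}, an estimate
\begin{equation}\label{eq:goal}
5K_f^2\geq24\chi_f-cw_1
\end{equation}
with $c\geq0$ implies $\delta_f\leq(3g-3+c/4)\rho$. We prove \eqref{eq:goal} with $c=60$ in (a) and with $c=32+2n$ in (b). For $k\geq4$ it follows from Proposition \ref{prop:main} and Lemma \ref{lem:HN}.

Let $k=3$, and use the notation of Section \ref{sec:slope}. Suppose first that $\alpha'\leq4\beta'$. Then
\[ \max\big(\beta',2\sqrt{\alpha'\beta'}\big)\geq\tfrac45(\alpha'+\beta'), \]
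as one sees from the first term if $4\alpha'\leq\beta'$ and from the second otherwise. So the families (I), (II), (III) give $N\geq\frac{29}{5}(\alpha'+\beta')$. Suppose next that $\alpha'\geq4\beta'$ and $q<g$. Then (I), (II), (IV) give
\[ N\geq6\alpha'+5\beta'\geq\tfrac{29}{5}(\alpha'+\beta'). \]
In both cases \eqref{eq:cut} and \eqref{eq:sum} yield $H\geq\frac{29}{5}|w|-12w_1$, and \eqref{eq:goal} follows from Lemma \ref{lem:HN}.

The remaining case for $k=3$ is $\alpha'\geq4\beta'$ and $q=g$, where $\tau=0$. The $a_i$ are functions on $Y$, so $d_{i(t)}\geq3(\#\{i\mid\alpha_i\geq t\}-1)$ for $0<t\leq w_1$. Therefore
\[ K_f^2\geq I\geq6\alpha'\geq\tfrac{24}{5}(\alpha'+\beta')\geq\tfrac{24}{5}(\chi_f-2w_1). \]

Now let $k=2$, and let $h$ be the genus of $Y$. This time we apply \eqref{eq:cut} with $q=p$. Write $a_i=x_i/x_1$ and $\alpha_i=w_i-w_{p+1}$ for $i\leq p$. Independent products $a_ia_j$ chosen by Lemma \ref{lem:prod}, together with all the products $a_iy$, give $N\geq5|\alpha|-2\alpha_1$. Hence
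\begin{equation}\label{eq:twoA}
K_f^2\geq5\chi_f-|\alpha|-6w_1 .
\end{equation}
For $i\leq p$, the moving part of $V_i$ is pulled back from a series on $Y$ of degree $d'=d_i/2\leq g-1=2h-2+n/2$. If that series is special, then $d'\geq2i-2$. If not, then $2i\leq2d'-2h+2\leq d'+n/2$. In either case $d_i\geq4i-4-n$. Using $d_i\geq2i-2$ for $i>p$, we obtain
\begin{equation}\label{eq:twoB}
K_f^2\geq I\geq4\chi_f+4|\alpha|-(8+2n)w_1 .
\end{equation}
Four times \eqref{eq:twoA} plus \eqref{eq:twoB} is \eqref{eq:goal} with $c=32+2n$.
\end{proof}

The second lemma is useful when $n$ is large. It rests on a Milnor--Wood bound for sections, as in \cite{Sm} and \cite{BKM}. For a topological approach to Szpiro's inequality in the hyperelliptic case, see \cite{BKP}.

\begin{lemma}\label{lem:inv}
Suppose that $g\geq2$ and that a very general fiber has an involution with $n$ fixed points and quotient of genus $h$. Then $\delta_f\leq(2\sigma(h)+n)\rho$ if $h\geq1$, and $\delta_f\leq(n+2)\rho$ if $h=0$.
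\end{lemma}

\begin{proof}
A finite cover of $B$ that is \'etale outside $S$ multiplies both $\delta_f$ and $\rho$ by its degree, if we replace $S$ by its preimage. The relative automorphism scheme is finite and unramified over $B\setminus S$. So after such a cover we may assume that the involution is defined on the family and that its fixed points are sections.

The involution extends to the stable model pointed by these sections, and the quotient defines a map $B\to\Mb_{h,n}$. We write $\delta'$ and $\psi_i$ for the degrees of the total boundary class and the cotangent classes on this family. A node $uv=t^m$ of the quotient lies either under two nodes of thickness $m$ or under one node of thickness $m/2$. Therefore $\delta_f\leq2\delta'$.

\medskip
\noindent\textbf{Claim.} $\psi_i\leq\rho$ for every $i$.

\medskip
\noindent\textit{Proof of claim.} Replace the $i$th marked point of the quotient curve by a boundary circle, and regard the other marked points as punctures. On the resulting mapping class group, the fractional Dehn twist coefficient $\phi$ is a homogeneous quasimorphism of defect at most one. It takes the value one on the boundary twist $T$, and it vanishes on any class fixing an essential arc with ends on the boundary (\cite{Ma}, \cite{IK}).

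Trivialize the $i$th cotangent line away from one point of $B\setminus S$. The monodromy then expresses $T^{\pm\psi_i}$ as a product of $b$ commutators and $|S|$ multitwists about vanishing cycles. By stability, the piece of the surface that contains the boundary after cutting along the vanishing cycles has negative Euler characteristic. Each multitwist thus fixes an essential arc, and $\phi$ vanishes on it. Also $|\phi|\leq1$ on commutators. It follows that $\psi_i\leq b+(b+|S|-1)=\rho+1$. Applying this to connected \'etale covers of $B\setminus S$ of arbitrarily large degree proves the claim.

\medskip
Suppose $h\geq1$. The total boundary of $\Mb_{h,n}$ is the sum of the rational tail divisors $\delta_{0;J}$, $|J|\geq2$, and the pullback of the boundary of $\Mb_h$ (of $\Mb_{1,1}$ if $h=1$). The $i$th cotangent class is the sum of $\sum_{J\ni i}\delta_{0;J}$ and the pullback of the nef cotangent class on $\Mb_{h,1}$ \cite[Chapter XVII]{ACG}. Each $\delta_{0;J}$ has nonnegative degree on $B$. Hence
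\[ 2\delta'\leq2\sigma(h)\rho+\sum_i\psi_i\leq(2\sigma(h)+n)\rho . \]
Suppose $h=0$, so that $n\geq6$. On $\Mb_{0,n}$ the sum of the cotangent classes is $\sum_{j=2}^{\lfloor n/2\rfloor}\frac{j(n-j)}{n-1}\Delta_j$, where $\Delta_j$ is the union of the boundary divisors with $j$ points on one side. Hence $2\delta'\leq\frac{n(n-1)}{n-2}\rho\leq(n+2)\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:szpiro}]
Put $F(g)=4\log_2(2g-2)$. We show by induction that $\sigma(g)\leq3g+F(g)$. For $2\leq g\leq10$ this follows from $\sigma(g)\leq4g+2$. Let $g\geq11$, so that $F(g)>12$, and let $C$ be a very general fiber.

If $C$ is hyperelliptic, then $\delta_f\leq(2g+4)\rho$ by Lemma \ref{lem:inv}. If $C$ is non-hyperelliptic and its weighted basis has index at least three, we are done by Lemma \ref{lem:small}(a).

Otherwise $C$ is a double cover of a curve of genus $h\geq1$, with $n=2g+2-4h$ branch points. Lemmas \ref{lem:small}(b) and \ref{lem:inv} give
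\[ \frac{\delta_f}{\rho}\leq3g+5+\frac n2\qquad\text{and}\qquad\frac{\delta_f}{\rho}\leq3g+3-\frac n2+2\big(\sigma(h)-3h\big). \]
Their average is
\[ \frac{\delta_f}{\rho}\leq3g+4+\sigma(h)-3h . \]
For $h=1$ the right side is at most $3g+7$. For $h\geq2$ it is at most $3g+4+F(h)$ by induction, and $4+F(h)\leq F(g)$ because $2(h-1)\leq g-1$.
\end{proof}

\end{document}
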